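# Willems' conjecture on Brauer character degrees holds for all large primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Willems conjectured that the squares of the degrees of the irreducible $p$-Brauer characters of a finite group $G$ sum to at least $|G|_{p'}$, with equality exactly when $G$ has a normal Sylow $p$-subgroup. We prove this for all finite groups and all primes larger than an absolute constant. For the remaining primes we reduce the inequality to finitely many alternating groups. We also disprove the block version of the conjecture proposed by Holm and Willems.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p$. For a finite-dimensional $k$-algebra $A$ put $s(A)=\dim A/J(A)$. This is the sum of the squares of the dimensions of the simple $A$-modules. For a finite group $G$ and $\alpha\in H^2(G,k^\times)$ put $s(G,\alpha)=s(k_\alpha G)$, and
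$$s(G)=s(G,1)=\sum_{\varphi\in\operatorname{IBr}_p(G)}\varphi(1)^2 .$$

**Conjecture (Willems [W]).** *We have $s(G)\ge |G|_{p'}$, with equality if and only if $G$ has a normal Sylow $p$-subgroup.*

This is the expected modular counterpart of $\sum\chi(1)^2=|G|$. It is the open problem to which Martínez-Pérez and Willems devote the last section of [MW]. The best previous results are as follows.

- Willems [W] established the conjecture for $p$-solvable groups, groups with cyclic Sylow $p$-subgroups, and groups of Lie type in characteristic $p$.
- Tong-Viet [TV] reduced the inequality to the following statement for simple groups $G$:
$$s(G,\alpha)\ge |G|_{p'}\quad\text{for all }\alpha\in H^2(G,k^\times).\tag{1}$$
He verified (1) for the sporadic groups and finitely many other simple groups.
- Malle [M] proved (1), and hence Willems' inequality, for $p=2$. He also proved (1) for groups of Lie type in characteristic different from $p$.

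For odd $p$, this left open the alternating groups and several infinite families in characteristic $p$, such as spin groups over prime fields. To my knowledge, the inequality was not known for any odd prime.

**Theorem A.** *There is an absolute constant $p_0$ such that, for every prime $p\ge p_0$, every finite group $G$ satisfies (1), and $s(G)=|G|_{p'}$ if and only if $G$ has a normal Sylow $p$-subgroup.*

**Theorem B.** *There is an absolute constant $n_0$ such that (1) holds for every prime $p$ and every finite simple group, except possibly for $A_n$ with $p$ odd and $2p\le n\le n_0$. Consequently:*

1. *Every finite group with no section isomorphic to $A_{2p}$ satisfies (1).*
2. *There is an absolute constant $c$ such that $|G|\le |G|_p^{\,c}\,s(G)$ for all finite groups $G$ and all primes $p$.*

Holm and Willems [HW] proposed a local version. It asserts that a block $B$ with defect group $D$ and $l(B)$ simple modules satisfies $\dim B\le l(B)\,|D|\,s(B)$. They proved this for cyclic blocks, tame blocks and blocks of $p$-solvable groups. See [LZ] for recent work on it.

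**Theorem C.** *The Holm–Willems conjecture is false for $p=2$ and for $p=3$, even if $l(B)$ is replaced by any fixed power of $l(B)$.*

Theorems A and B use the classification of finite simple groups. Their constants are effective, but I have not computed them. I have also not checked the finitely many remaining alternating groups, so Willems' inequality remains open for finitely many odd primes.

The main work is in Section 4. There we construct defect zero characters of very large degree for $S_m$ and its double cover, with $m$ very close to a prescribed $n$.

## 2. Reduction to simple groups

Call a nonabelian simple group $S$ of order divisible by $p$ **good** if it satisfies (1) and $s(S)>|S|_{p'}$.

**Lemma 2.1.** *(a) If $H\le G$, then $s(H,\alpha)\le s(G,\alpha)$.*

*(b) Let $N\trianglelefteq G$. Let $V$ run over the simple $k_\alpha N$-modules, with inertia groups $I_V$. For suitable classes $\beta_V$,*
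$$s(G,\alpha)=\sum_V(\dim V)^2\,|G:I_V|\,s(I_V/N,\beta_V).$$
*Here $\beta_V=1$ if $\alpha$ and $V$ are trivial. In particular, $s(G,\alpha)\le|G:N|\,s(N,\alpha)$.*

*Proof.* Part (a) holds because $k_\alpha H\cap J(k_\alpha G)$ is a nilpotent ideal of $k_\alpha H$.

By Clifford theory, the simple modules over $V$ correspond to the simple $k_{\beta_V}[I_V/N]$-modules $U$, and have dimensions $|G:I_V|\dim V\dim U$. The orbit of $V$ has $|G:I_V|$ members. This gives (b). ∎

For $c=1$, part (a) of the next result is Tong-Viet's reduction.

**Proposition 2.2.** *Let $\mathcal S$ be the set of nonabelian simple sections of $G$ of order divisible by $p$.*

*(a) Let $c\ge1$. If $|S|\le|S|_p^c\,s(S,\beta)$ for all $S\in\mathcal S$ and all $\beta$, then $|G|\le|G|_p^c\,s(G,\alpha)$ for all $\alpha$.*

*(b) If all $S\in\mathcal S$ are good, then $s(G)=|G|_{p'}$ if and only if $G$ has a normal Sylow $p$-subgroup.*

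*Proof.* We use induction on $|G|$. Both parts are clear if $G$ is trivial or simple. Otherwise, let $N$ be a minimal normal subgroup. Lemma 2.1 and induction give
$$s(G,\alpha)\ \ge\ \sum_V(\dim V)^2\frac{|G:N|}{|I_V:N|_p^c}\ \ge\ s(N,\alpha)\frac{|G:N|}{|G:N|_p^c}\ \ge\ \frac{|G|}{|G|_p^c}.$$
This proves (a).

Since $s(G)=s(G/O_p(G))$, the "if" part of (b) is clear, and for the converse we may assume $O_p(G)=1$. Let $P$ be a Sylow $p$-subgroup, and suppose $s(G)=|G|_{p'}$. Equality in the display, with $c=1$ and $\alpha=1$, forces
$$s(N)=|N|_{p'},\qquad s(G/N)=|G/N|_{p'},\qquad p\nmid|G:I_V|\ \text{ for all }V.$$
By induction, $N$ is a $p'$-group and $PN\trianglelefteq G$. Hence $P\le I_V$ for all $V$.

By Brauer's permutation lemma, $P$ stabilizes every conjugacy class of $N$. These classes have size prime to $p$, so each meets $C_N(P)$. A finite group is not a union of conjugates of a proper subgroup, so $C_N(P)=N$. Thus $P=O_p(PN)\le O_p(G)=1$. ∎

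**Lemma 2.3.** *A nonabelian simple group $S$ with a nontrivial cyclic Sylow $p$-subgroup is good.*

*Proof.* We follow [HW, Prop. 3.1]. Let $B$ be a block with cyclic defect group $D$, and put $m=(|D|-1)/l(B)$. The Brauer tree shows that the Cartan numbers satisfy $c_{ij}\le m+\delta_{ij}$. By Cauchy–Schwarz,
$$\dim B\le m\Big(\sum_{\varphi\in\operatorname{IBr}(B)}\varphi(1)\Big)^2+s(B)\le|D|\,s(B).$$
Since $k_\alpha S$ is a sum of blocks of a central $p'$-extension of $S$, this gives (1).

Equality for the principal block of $S$ would force all its Brauer degrees to equal $1$. That block would then have only one simple module, so $S$ would have a normal $p$-complement, which is impossible. ∎

## 3. Groups of Lie type in characteristic $p$

Let $G$ be the group of fixed points of a Steinberg endomorphism of a simple, simply connected algebraic group $\mathbf G$ in characteristic $p$. Put $Z=Z(G)$, and suppose that $S=G/Z$ is nonabelian simple.

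**Theorem 3.1.** *The group $S$ is good.*

*Proof.* By Steinberg [St, §13], the simple $kG$-modules are the restrictions of the $\mathbf G$-modules $L(\lambda)$ with
$$\lambda\in\Lambda=\Big\{\sum m_i\varpi_i:\ 0\le m_i<q_i\Big\}.$$
Here the $\varpi_i$ are the fundamental weights, and the $q_i$ are the powers of $p$ attached to the endomorphism. For $\xi=\sum(q_i-1)\varpi_i$, the Steinberg module $\mathrm{St}=L(\xi)$ is projective of dimension $|G|_p$, and $Z$ acts trivially on it.

Put $d_\lambda=\dim L(\lambda)$, and let $P(\lambda)$ be the projective cover of $L(\lambda)$. The map $\lambda\mapsto\lambda'=\xi-\lambda$ is an involution of $\Lambda$.

We use a classical way of locating $P(\lambda)$; see [Hu]. The module $L(\lambda)\otimes L(\lambda')$ has highest weight $\xi$. It therefore has $\mathrm{St}$ as a composition factor, and hence as a $kG$-summand. So the projective module $\mathrm{St}\otimes L(\lambda')^*$ maps onto $L(\lambda)$, which gives
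$$\dim P(\lambda)\le|G|_p\,d_{\lambda'}.\tag{2}$$

The exceptional part of the Schur multiplier of $S$ is a $p$-group. Hence each $k_\alpha S$ is the summand of $kG$ belonging to some character $\zeta$ of $Z$. Let $\Lambda_\zeta$ label its simple modules, and put $s_\zeta=\sum_{\lambda\in\Lambda_\zeta}d_\lambda^2$. The involution maps $\Lambda_\zeta$ onto $\Lambda_{\zeta^{-1}}$, and $s_\zeta=s_{\zeta^{-1}}$ by duality. Therefore
$$|S|_{p'}=\sum_{\lambda\in\Lambda_\zeta}d_\lambda\frac{\dim P(\lambda)}{|G|_p}\le\sum_{\lambda\in\Lambda_\zeta}d_\lambda d_{\lambda'}\le\sum_{\lambda\in\Lambda_\zeta}\frac{d_\lambda^2+d_{\lambda'}^2}2=s_\zeta .$$
For $\zeta=1$ the last inequality is strict, because $d_0\ne d_\xi$. ∎

Squaring and summing (2) also proves the stronger Conjecture 5.1 of [MW] for these groups.

## 4. Alternating groups

In this section $p$ is odd, and $\alpha$ is either trivial or the class of a Schur double cover of $S_n$. Constants implied by $O$ and $\ll$ are absolute unless a subscript is shown.

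**Theorem 4.1.** *(a) There is an absolute constant $C$ such that $s(S_n,\alpha)\ge n!\,e^{-Cn/p}$ whenever $p\ge C$ and $n\ge2p$.*

*(b) For fixed $p$ and $n\to\infty$, we have $s(S_n,\alpha)\ge n!\,e^{-(4/p^2+o(1))n}$.*

As in Malle's treatment of $p=2$, we mostly use one large character of a slightly smaller symmetric group. The hardest range is $p\asymp\sqrt n$. There we need a $p$-core that follows the Plancherel limit shape very closely and has size $n-O(1)$.

### 4.1. Partitions

For a partition $\mu$, let $H(\mu)$ be the product of its hook lengths, and let $\mathrm{Pl}(\mu)=|\mu|!/H(\mu)^2$ be its Plancherel measure. The corresponding character has squared degree $|\mu|!\,\mathrm{Pl}(\mu)$. It has defect zero if $\mu$ is a $p$-core, that is, if $p\nmid H(\mu)$.

Put $X(\mu)=\{\mu_i-i:i\ge1\}$. The hook lengths of $\mu$ are the differences $x-y$ with $y<x$, $x\in X(\mu)$ and $y\in\mathbb Z\setminus X(\mu)$.

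Let $\lambda=(\lambda_1>\dots>\lambda_t)$ be a strict partition of $m$, viewed also as a set of positive integers. Its *double* $\tilde\lambda$ is the partition of $2m$ with Frobenius symbol $(\lambda_1,\dots,\lambda_t\mid\lambda_1-1,\dots,\lambda_t-1)$. Frobenius' degree formula gives
$$H(\tilde\lambda)=2^t\bar H^2,\qquad\text{where}\quad \bar H=\prod_i\lambda_i!\prod_{i<j}\frac{\lambda_i+\lambda_j}{\lambda_i-\lambda_j}.$$

By Schur's theorem (see [HH]), $\lambda$ labels one spin character if $m-t$ is even and two if $m-t$ is odd. Each has degree $2^{\lfloor(m-t)/2\rfloor}m!/\bar H$. They have defect zero if $\tilde\lambda$ is a $p$-core. Their squared degrees sum to $m!\,\mathrm{Pl}'(\lambda)$, where $\mathrm{Pl}'(\lambda)=2^mm!/H(\tilde\lambda)$. Since $1\le4^m/\binom{2m}m\le2m+1$, we have
$$\mathrm{Pl}(\tilde\lambda)\le\mathrm{Pl}'(\lambda)^2\le(2m+1)\,\mathrm{Pl}(\tilde\lambda).\tag{3}$$

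Let $\sigma_\lambda:\mathbb Z\to\{0,\pm1\}$ be the odd function that equals $-1$ on $\lambda$ and $+1$ on all other positive integers. Then $X(\tilde\lambda)=\sigma_\lambda^{-1}(-1)$. Call $\lambda$ **admissible** if $\sigma_\lambda(x)\le\sigma_\lambda(x+p)$ for all $x$. In that case $X(\tilde\lambda)$ is closed under subtracting $p$, so $\tilde\lambda$ is a $p$-core.

### 4.2. An estimate for hook products

For real $x$, put $\rho_\mu(x)=1$ if $\lfloor x\rfloor\in X(\mu)$, and $\rho_\mu(x)=0$ otherwise. For $R>0$, let $\nu_R$ be the distribution of $R\sin2\pi y$ with $y$ uniform in $[0,1]$, and put $\rho_R(x)=\nu_R((x,\infty))$. Define
$$\omega_\mu(x)=\int_x^\infty\rho_\mu,\qquad\omega_R(x)=\int_x^\infty\rho_R,\qquad F=\omega_\mu-\omega_R.$$
The function $F$ is $1$-Lipschitz and has compact support. Since $\int(\omega_\mu-\omega_\emptyset)=|\mu|$ and $\int(\omega_R-\omega_\emptyset)=R^2/4$, we have
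$$|\mu|=R^2/4+\int F.\tag{4}$$

For any compactly supported Lipschitz function $F$, we have the standard identities
$$E(F):=\frac12\iint\Big(\frac{F(x)-F(y)}{x-y}\Big)^2dx\,dy=\frac12\int|t|\,|\hat F(t)|^2dt=-\iint\log|x-y|\,F'(x)F'(y)\,dx\,dy,$$
where $\hat F(t)=\int F(x)e^{-itx}dx$. Hence $\sqrt E$ is a norm, and
$$E(F)\le\pi\|F\|_2\|F'\|_2.\tag{5}$$

The next lemma is a form of the hook integral of Logan–Shepp [LS] and Vershik–Kerov [VK].

**Lemma 4.2.** *Let $R\ge1$. Suppose that $F=\omega_\mu-\omega_R$ vanishes outside $[-100R,100R]$, and that $|F|\le3$ outside $[-R,R]$. Then*
$$-\log\mathrm{Pl}(\mu)\le E(F)+O(R).$$

*Proof.* Put $\theta=R/2$. Since $|\mu|!\ge\theta^{2|\mu|}e^{-\theta^2}$, we have
$$-\log\mathrm{Pl}(\mu)\le\theta^2+2\sum_h\log(h/\theta),$$
where $h$ runs over the hook lengths.

For a hook $h=x-y$, replace $\log h$ by the average of $\log(x'-y')$ over $[x,x+1]\times[y,y+1]$. The error is $O(h^{-2})$, and each length occurs $O(R)$ times. Thus, up to an error $O(R)$, the sum $2\sum_h\log(h/\theta)$ equals
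$$2\iint_{y<x}\rho_\mu(x)(1-\rho_\mu(y))\log\frac{x-y}\theta\,dx\,dy=\iint K(a-b)\,d\nu(a)\,d\nu(b).$$
Here $\nu=-\rho_\mu'$ is a finitely supported signed measure of mass $1$, and
$$K(d)=\tfrac12d^2\log(|d|/\theta)-\tfrac34d^2,\qquad K''(d)=\log(|d|/\theta).$$

Put $U=K*\nu_R$. The measure $\nu_R$ is the equilibrium measure of $[-R,R]$, an interval of capacity $\theta$. So $U''=0$ on $[-R,R]$, and $U''=O(1)$ on $[-100R,100R]$.

As $U$ is even, it is constant on $[-R,R]$. For $Y=2\sin2\pi y$, the means of $Y^2$ and $Y^2\log|Y|$ are $2$ and $1$. Hence this constant is $U(0)=-\theta^2$.

Finally, $\nu=\nu_R+F''$. Integration by parts gives
$$\iint K(a-b)\,d\nu(a)\,d\nu(b)=-\theta^2+2\int U''F+E(F).$$
The middle term is $O(R)$, which proves the lemma. ∎

### 4.3. Cores of prescribed shape and size

**Lemma 4.3.** *Let $b:\mathbb Z\to[-1,1]$ be odd, $p$-periodic and not identically zero. Let $N\ge p^2/256$ exceed a suitable absolute constant. Then there are $R\ge\sqrt N/2$ and admissible $\lambda,\kappa$ such that, with $\mu=\tilde\kappa$:*

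1. *$X(\tilde\lambda)$ contains every integer $x$ with $x<Rb(x)$, and none with $x>Rb(x)$;*
2. *$|\omega_\mu-\omega_{\tilde\lambda}|\le2$ everywhere;*
3. *$N-O(R/p)\le|\mu|\le N$;*
4. *$\mu$ and $R$ satisfy the hypotheses of Lemma 4.2.*

*Proof.* List the positive integers $x$ with $b(x)>0$ in increasing order of $x/b(x)$, breaking ties arbitrarily. Let $\lambda$ be a nonempty initial segment of this list, and let $R$ be the ratio belonging to its last member. Then $\lambda\subset[1,R]$, and
$$\sigma_\lambda(x)=\operatorname{sign}(x-Rb(x))\quad\text{whenever }x\ne Rb(x).$$
On each residue class modulo $p$, the function $x-Rb(x)$ is strictly increasing. So $\lambda$ is admissible and satisfies property 1.

The sizes of successive initial segments can differ by as much as $R$. We fill these gaps using the affine Weyl group of type $C$.

Put $v=(p-1)/2$. All congruences below are modulo $p$. Define involutions $g_0,\dots,g_v$ of $\mathbb Z$ as follows:

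- $g_0$ swaps $x-1$ and $x+1$ for all $x\equiv0$;
- for $1\le i\le v$, the map $g_i$ swaps $x$ and $x+1$ for all $x\equiv i$ and all $x\equiv-i-1$.

Each $g_i$ is an odd function and commutes with translation by $p$. So $\sigma\mapsto\sigma\circ g_i$ acts on admissible partitions.

For an integer $z$, we have $\omega_\mu(z)=|\{x\in X(\mu):x\ge z\}|$. Hence $g_i$ changes this value only if $z\equiv i+1$ or $z\equiv-i$, and then by at most $1$. These sets of residues are disjoint for distinct $i$.

For $1\le j\le v$, consider
$$t_j=g_{j-1}\cdots g_1\,g_0\,g_1\cdots g_{v-1}\,g_v\,g_{v-1}\cdots g_j.$$
It adds $p$ to the integers $\equiv j$, subtracts $p$ from those $\equiv-j$, and fixes all others. This word has length $p-1$ and contains each $g_i$ at most twice.

If $\lambda^-$ and $\lambda$ are successive initial segments, then $\sigma_\lambda=\sigma_{\lambda^-}\circ t_j^{\pm1}$ for some $j$. Applying the letters one at a time gives a path of admissible partitions $\kappa$ from $\lambda^-$ to $\lambda$. Along this path:

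- $|\omega_{\tilde\kappa}-\omega_{\tilde\lambda}|\le2$;
- $\kappa\subset[1,R+2p]$;
- each step changes $|\tilde\kappa|$ by $O(R/p+1)$.

Concatenate these paths, starting at $\emptyset$. Let $\kappa$ be the term just before the first term whose double has size greater than $N$. Take the $\lambda$ and $R$ of the path containing this step. Then
$$N<R(R+1)+O(R+p).$$
Since $p\le16\sqrt N$ and $N$ is large, it follows that $R\ge\sqrt N/2$, and hence $p\le32R$.

Properties 2 and 3 follow. So does property 4, because $|\omega_{\tilde\lambda}-\omega_R|\le1$ outside $[-R,R]$ and $R+2p+1\le100R$. ∎

We apply Lemma 4.3 with $N=n$ if $\alpha$ is trivial, and with $N=2n$ otherwise. In the first case we use the defect zero character labelled by $\mu$. In the second we use the defect zero spin characters labelled by $\kappa$.

We have $n!/m!\le n^{n-m}$ for $m\le n$. So Lemma 2.1(a), inequality (3) and Lemma 4.2 give, in both cases,
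$$\log\frac{n!}{s(S_n,\alpha)}\le\frac nN\,E(F)+O\Big(R+\frac{R\log n}p\Big).\tag{6}$$
It remains to choose $b$ so that $E(F)$ is small.

### 4.4. Proof of Theorem 4.1(a)

**The case $p>16\sqrt n$.** Put $d=\lceil8\sqrt n\rceil$, and let $N\le2n$. By the Robinson–Schensted correspondence, the Plancherel measure of $\{\mu\vdash N:\mu_1\ge d\}$ is the probability that a random permutation has an increasing subsequence of length $d$. This is at most
$$\binom Nd\frac1{d!}\le\Big(\frac{e^2N}{d^2}\Big)^d\le4^{-d}.$$
The same bound holds for the first column.

If the first row and first column are both shorter than $d$, then all hooks are shorter than $p$. So the partitions of $N$ that are not $p$-cores have total measure at most $2\cdot4^{-d}$.

There are at most $e^{3\sqrt n}$ partitions of $n$. By (3) and Cauchy–Schwarz, the strict $\lambda\vdash n$ for which $\tilde\lambda$ is not a $p$-core have total $\mathrm{Pl}'$-measure at most
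$$\big(2(2n+1)e^{3\sqrt n}4^{-d}\big)^{1/2}<\tfrac12 .$$
Hence $s(S_n,\alpha)\ge n!/2$ for both choices of $\alpha$.

**The case $p\le16\sqrt n$.** Let $\tau$ be the golden ratio, and let $\langle x\rangle$ be the residue of $x$ modulo $p$ in $(-p/2,p/2)$. Apply Lemma 4.3 with
$$b(x)=\sin\big(2\pi\tau\langle x\rangle\big).$$

For an interval $I=[x,x+u)$ put
$$V(I)=\rho_R(x)-\rho_R(x+u),\qquad\Delta(I)=\int_I(\rho_{\tilde\lambda}-\rho_R).$$
Call $I$ *plain* if it has integer endpoints and $\langle\cdot\rangle$ takes consecutive values on the integers in $I$.

Let $f$ be a Fibonacci number. Then $|\tau-a/f|<f^{-2}$ for some $a$ prime to $f$. So any $f$ consecutive multiples of $\tau$ lie, modulo $1$, within $1/f$ of $f$ equally spaced points. An arc of length $\rho$ therefore contains $f\rho+O(1)$ of them.

The set $\{y\in\mathbb R/\mathbb Z:R\sin2\pi y>z\}$ is an arc of length $\rho_R(z)$. Let $I=[x,x+f)$ be plain. By property 1, the number $|X(\tilde\lambda)\cap I|$ lies between $f\rho_R(x+f)-O(1)$ and $f\rho_R(x)+O(1)$. Thus
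$$|\Delta(I)|\le fV(I)+O(1).$$

Now let $I$ be plain of any length $u$. Let $f$ be the largest Fibonacci number not exceeding $\min(u,\sqrt{u/V(I)})$. Cut $I$ into at most $u/f$ intervals of length $f$ and $O(\log2u)$ intervals of smaller Fibonacci length. Since $V$ is additive, we get
$$|\Delta(I)|\ll u/f+\log2u+fV(I)\ll\log2u+\sqrt{uV(I)}.$$

An arbitrary interval of length $u\ge1$ consists of at most $u/p$ plain intervals of length $p$, at most two shorter plain intervals, and two pieces of length at most $1$. Put $\delta=(\log p)/p$. By Cauchy–Schwarz and property 2,
$$|F(x+u)-F(x)|\ll\log2u+\delta u+\sqrt{u\,V([x,x+u))}\qquad(u\ge1).\tag{7}$$

Put $\Psi(u)=\int(F(x+u)-F(x))^2dx$, so that $E(F)=\int_0^\infty\Psi(u)u^{-2}du$. We bound $\Psi$ in three ranges.

- For $u\le1$, the Lipschitz property gives $\Psi(u)\ll Ru^2$.
- For $1\le u\le200R$, we use (7) and the identity $\int V([x,x+u))\,dx=u$. They give $\Psi(u)\ll R\log^22u+R\delta^2u^2+u^2$.
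- For $u\ge200R$, the function $\Psi$ is constant.

Integrating, we obtain
$$E(F)\ll R+\delta^2R^2 .$$

Estimate (7) also gives $\sup|F|\ll\sqrt R+\delta R$. As $p$ is large and $R\ge p/32$, equation (4) yields $N\ge|\mu|\ge R^2/8$. So $R\ll\sqrt n$, and (6) becomes
$$\log\frac{n!}{s(S_n,\alpha)}\ll\sqrt n+\frac{n\log^2p}{p^2}+\frac{\sqrt n\log n}p\ll\frac np .$$
The last step uses $\sqrt n\le16n/p$. ∎

### 4.5. Proof of Theorem 4.1(b)

Apply Lemma 4.3 with $b(x)=\sin(2\pi x/p)$. Put
$$\gamma(x)=\frac1p\,|\{j\bmod p:Rb(j)>x\}|,\qquad F_0(x)=\int_x^\infty(\gamma-\rho_R).$$

The numbers $b(j)$ are the Chebyshev nodes $\cos((2i-1)\pi/2p)$, $1\le i\le p$. Also, $\rho_R(R\cos\phi)=\phi/\pi$ for $0\le\phi\le\pi$. Hence $|\gamma-\rho_R|\le1/(2p)$.

The uniform measure on the points $Rb(j)$ has the same first two moments as $\nu_R$. So $F_0$ is supported on $[-R,R]$, and $\int F_0=0$. Wirtinger's inequality gives $\|F_0\|_2\le(2R/\pi)\|F_0'\|_2$. By (5),
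$$E(F_0)\le2R\,\|F_0'\|_2^2\le R^2/p^2 .$$

The function $\gamma$ has $p$ jumps. By property 1, the functions $\gamma$ and $\rho_{\tilde\lambda}$ have the same integral over any interval $[x,x+p]$, $x\in\mathbb Z$, that contains no jump. Together with property 2, this gives $F-F_0=O_p(1)$.

So $E(F-F_0)=O_p(R)$ by (5), and $R^2=(4+o(1))N$ by (4) and property 3. The triangle inequality for $\sqrt E$ now gives $E(F)\le(4/p^2+o(1))N$. The claim follows from (6). ∎

**Corollary 4.4.** *There is an absolute constant $n_0$ such that $A_n$ is good whenever $p$ is odd, $n\ge2p$ and $n>n_0$.*

*Proof.* For $n\ge8$, both classes in $H^2(A_n,k^\times)$ are restrictions of the classes $\alpha$ considered above. By Lemma 2.1(b), it suffices to show that $s(S_n,\alpha)>n!/(n!)_p$.

We have $\log(n!)_p\ge(n/2p)\log p$. So Theorem 4.1(a) settles every $n\ge2p$ once $p>e^{2C}$.

For each of the finitely many other odd primes, $\log(n!)_p\sim n\log p/(p-1)$. Moreover $4(p-1)/p^2\le8/9<\log p$. So Theorem 4.1(b) settles all large $n$. ∎

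## 5. Groups of Lie type in characteristic $r\ne p$

Here (1) is due to Malle [M, Thm. 4.3]. We also need strict inequality, so we give a complete variant of his argument with regular semisimple elements.

**Proposition 5.1.** *Let $p$ be odd. Let $S$ be simple of Lie type in characteristic $r\ne p$, with $p\mid|S|$. Suppose that $S$ is not the Tits group and has no exceptional Schur multiplier. Then $S$ is good.*

*Proof.* By Lemma 2.3, we may assume that the Sylow $p$-subgroups are not cyclic. Write $S=G/Z$ with $G$ of simply connected type, and let $G^*$ be the dual group.

We use the following standard facts [BM], [HM, Prop. 1]. Each class of semisimple $p'$-elements $g\in G^*$ determines a nonempty union of blocks of $G$, and different classes give disjoint unions. All Brauer degrees in this union are divisible by $|G^*:C_{G^*}(g)|_{r'}$. Its characters lie over one character $\hat g$ of $Z_{p'}$. For each maximal torus $T$ of $G^*$, the map $g\mapsto\hat g$ is a homomorphism from $T_{p'}$ onto $\operatorname{Irr}(Z_{p'})$.

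We shall use only elements $g\ne1$. The trivial character is then never counted, so strictness follows automatically.

Suppose that $T$ has a cyclic Sylow $\ell$-subgroup for some prime $\ell\neq p$, and that $C_{G^*}(x)=T$ for an element $x\in T$ of order $\ell$. Put
$$w=|N_{G^*}(\langle x\rangle):T|,\qquad M=|G^*:T|_{r'},\qquad\eta=M/|G|_r.$$
Then $w\le\ell-1$. In each fibre of $T_{p'}\to\operatorname{Irr}(Z_{p'})$, a proportion of at least $1-1/\ell\ge w/(w+1)$ of the elements have order divisible by $\ell$. Each such element has centralizer $T$ and at most $w$ conjugates in $T$. So, for every $\alpha$, these elements contribute at least
$$\frac{|T|_{p'}M^2}{(w+1)|Z|_{p'}}=\frac{\eta M_p}{w+1}\,|S|_{p'}\tag{8}$$
to $s(S,\alpha)$. It therefore suffices to find $T$ with $\eta M_p\ge w+1$.

Below, $\ell$ is a Zsigmondy prime not dividing $|Z|$, and $x$ is regular. The Sylow $\ell$-subgroups of $G$ are cyclic, so $\ell\ne p$. For the tori, their normalizers and the Sylow structure, see [MT, §§24–25] and [M, §4].

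**Linear and unitary groups of degree $n$.** Put $Q=q$ in the linear case and $Q=-q$ in the unitary case. Let $e$ be the order of $Q$ modulo $p$, and put $a=\lfloor n/e\rfloor$. Since the Sylow $p$-subgroups are not cyclic, either $e=1$ and $n\ge3$, or $e\ge2$ and $a\ge2$.

Put $m=n$ if $n\equiv1\pmod e$, and $m=n-1$ otherwise. Take $T$ of order $|Q^n-1|/|Q-1|$ or $|Q^{n-1}-1|$, respectively. Choose $\ell$ so that $Q$ has order $m$ modulo $\ell$. The Zsigmondy exceptions $(Q,m)=(2,6),(-2,3)$ do not occur.

Then $w=m$. We have $M=\prod|Q^i-1|$ and $\eta=\prod|1-Q^{-i}|$, where the products run over $1\le i<n$ if $m=n$, and over $2\le i\le n$, $i\ne n-1$, otherwise.

For $m=n-1$ this gives $\eta>0.57$. For $m=n$ it gives $\eta>0.288$ if $Q=2$, $\eta>0.56$ if $Q=3$, and $\eta>0.68$ otherwise. There are three cases.

- If $e=1$, then $Q\ne2,3$, and $\eta M_p\ge0.68\,p^{n-1}\ge n+1$.
- If $m=n-1$, then $w+1=n\le(p-1)(a+1)-1\le0.57\,p^a\le\eta M_p$.
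- If $e\ge2$ and $n=ea+1$, then $w+1\le(p-1)a+2$ and $M_p\ge p^a$. Also $M_3\ge3^{a+1}$ if $p=3$ and $a\ge3$. Hence $\eta M_p\ge w+1$, unless $Q=2$ and $(n,p)=(9,5)$ or $(5,3)$.

For $\mathrm{SL}_9(2)$ and $p=5$, add the contributions (8) for $m=9$ and $m=8$. This suffices, since $0.288\cdot\frac{25}{10}+0.57\cdot\frac59>1$.

For $\mathrm{SL}_5(2)$ and $p=3$, the classes of elements of orders $31$, $7$ and $5$ contribute at least
$$6\cdot315^2+2\cdot465^2+651^2>1111040=|S|_{3'}.$$

**Other classical groups.** Put $\Pi=\prod_{1\le i<m}(q^{2i}-1)$, and choose $m$ and $T$ as follows.

| Type | $m$ | order of $T$ | $M$ |
|---|---|---|---|
| $B_n,\ C_n$ | $n$ | $q^m+1$ | $(q^m-1)\Pi$ |
| ${}^2D_n$ | $n$ | $q^m+1$ | $\Pi$ |
| $D_n$, $n$ odd | $n$ | $q^m-1$ | $\Pi$ |
| $D_n$, $n$ even | $n-1$ | $(q^m-1)(q-1)$ | $(q^m+1)\frac{q^n-1}{q-1}\Pi$ |

Choose $\ell$ so that $q$ has order $2m$ modulo $\ell$ in the first two rows, and order $m$ in the last two. Our hypotheses exclude $q=2$, $m\le3$ in the first row. So $\ell$ exists, $w\le2m$ and $\eta>0.64$.

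Let $e\le(p-1)/2$ be the order of $q^2$ modulo $p$. Let $a$ be the number of displayed factors of $M$ divisible by $p$, counting the factors of $\Pi$ separately. Then $m\le e(a+1)$.

We have $a\ge2$. This is clear if $m>2e$. Otherwise, noncyclicity forces $n=2e$ in the first or last row, and there $a=2$. Now
$$w+1\le(p-1)(a+1)+1\le0.64\,p^a$$
unless $(p,a)=(3,2)$. In that case $m\le3$, so we are in the first row with $q\ge4$ or in the last row. Then $\eta>7/9$, and $\eta M_3\ge7\ge w+1$.

**Exceptional groups.** In types ${}^2B_2$ and ${}^2G_2$, the relevant Sylow subgroups are cyclic. In the other types take the following tori, where $\Phi_i=\Phi_i(q)$ is the cyclotomic value.

| Type | order of $T$ | $w$ |
|---|---|---|
| $G_2$ | $\Phi_3$ or $\Phi_6$, chosen prime to $3$ | $6$ |
| ${}^3D_4$ | $\Phi_{12}$ | $4$ |
| $F_4$ | $\Phi_{12}$ | $12$ |
| ${}^2F_4(q)$, $q=2^{2j+1}\ge8$ | $q^2-\sqrt{2q^3}+q-\sqrt{2q}+1$ | $12$ |
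| $E_6,\ {}^2E_6$ | $\Phi_9,\ \Phi_{18}$ | $9$ |
| $E_7$ | $\Phi_1\Phi_7$ | $14$ |
| $E_8$ | $\Phi_{24}$ | $24$ |

The order formulas give $\eta>0.6$. Noncyclicity gives $M_p\ge25$, and $M_p\ge49$ in type $E_8$. So $\eta M_p\ge w+1$ in every case. ∎

## 6. Proofs of Theorems A and B

For $p=2$, all simple groups satisfy (1) by [M].

Let $p$ be odd, and let $S$ be nonabelian simple of order divisible by $p$. By the classification, Lemma 2.3, Theorem 3.1, Corollary 4.4 and Proposition 5.1, the group $S$ is good unless it belongs to one of two finite lists:

- the sporadic groups, the Tits group, and the groups of Lie type with exceptional Schur multiplier;
- the groups $A_n$ with $2p\le n\le n_0$.

The groups in the first list satisfy (1) by [TV, Prop. 2.1]; see also [M]. This proves the first assertion of Theorem B.

Consequence 1 follows from Proposition 2.2(a) with $c=1$. For consequence 2, choose $c\ge1$ with $3^c\ge n_0!$ and apply the same proposition.

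Finally, let $p_0$ exceed $n_0$ and every prime dividing the order of a group in the first list. For $p\ge p_0$, every nonabelian simple group of order divisible by $p$ is good. Proposition 2.2 now gives Theorem A. ∎

## 7. Proof of Theorem C

Holm and Willems [HW, §1.2] observed that a block $b$ with defect group $Q$ can satisfy
$$\varrho(b):=\frac{\dim b}{|Q|\,s(b)}>1.$$
We use the following two examples; see [JLPW].

- The principal $2$-block of $A_5$ has dimension $44$, Brauer degrees $1,2,2$, and $|Q|=4$. So $\varrho=11/9$.
- The faithful $3$-block of positive defect of $2.A_7$ has dimension $1224$, Brauer degrees $4,4,6,6$, and $|Q|=9$. So $\varrho=17/13$.

Under direct powers, both $\varrho$ and the number of simple modules grow exponentially. Wreath products keep the exponential growth of $\varrho$ but make the number of simple modules subexponential.

After passing to a direct power, let $b$ be a block of a group $H$ with $\varrho(b)>4$. Its defect group $Q$ is nontrivial. Put $G=H\wr S_m$ and $N=H^m$.

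The block $b^{\otimes m}$ of $N$ is $G$-stable, and its defect group satisfies $C_G(Q^m)\le N$. Hence it is covered by a unique block $B$ of $G$ [A, Thm. 15.1]. Let $D$ be a defect group of $B$. Then
$$\dim B=m!\,(\dim b)^m,\qquad s(B)\le m!\,s(b)^m,\qquad|D|\le|Q|^m(m!)_p\le(2|Q|)^m.$$
The middle inequality holds because $J(b^{\otimes m})B$ is a nilpotent ideal of $B$ of codimension $m!\,s(b)^m$. It follows that
$$\frac{\dim B}{|D|\,s(B)}\ge\Big(\frac{\varrho(b)}2\Big)^m>2^m.\tag{9}$$

By Clifford theory, $l(B)$ is the number of $l(b)$-tuples of $p$-regular partitions of total size $m$. This number is $e^{O_b(\sqrt m)}$. So the left side of (9) eventually exceeds every fixed power of $l(B)$. ∎

For an explicit example, take $p=2$, $H=A_5^8$, and $b$ the principal block. Then $\varrho(b)=(11/9)^8>4.97$ and $l(b)=6561$. Evaluating the generating function for $l(B)$ at $1/2$ gives
$$l(B)\le2^m\prod_{j\ge1}(1+2^{-j})^{6561}\le2^me^{6561}.$$
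By (9), the principal $2$-block of $A_5^8\wr S_m$ violates the Holm–Willems conjecture for every $m\ge31000$.
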